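\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=(\alph*)}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prob}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newenvironment{pa}{\par\medskip\noindent\refstepcounter{equation}\textbf{\theequation.}\ \ignorespaces}{\par\medskip}
\newenvironment{assumption}{\begin{quote}\itshape}{\end{quote}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
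\newcommand{\wt}{\widetilde}
\newcommand{\ty}{\mathsf}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\slope}{sl}

\title{Fields of Values and Orders of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi$ be an irreducible character of a finite group $G$, with field of values $\Q(\chi)$ and conductor $c$. Hung--Navarro--Tiep have asked whether $c\,[\Q_c:\Q(\chi)]$ always divides $|G|$, and have shown that this would follow from the inductive Feit condition for all finite simple groups. We prove the divisibility unconditionally. As a consequence we determine, for every $n$, the fields of values of the irreducible characters of the groups of order $n$.
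\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification.} 20C15, 20C33.\\
\textit{Keywords.} Fields of values, conductor, Galois action, Lusztig series.

\section{Introduction}

\begin{pa}
Let $E$ be an abelian number field. Its conductor $c(E)$ is the least $c\geqslant 1$ such that $E$ lies in the $c$th cyclotomic field $\Q_c$. We set
\[
\Delta(E)=c(E)\,[\Q_{c(E)}:E].
\]
If $G$ is a finite group and $\chi\in\Irr(G)$ has field of values $E=\Q(\chi)$, then we write $c(\chi)$ and $\Delta(\chi)$ for these numbers. Fein--Gordon \cite{FG72} observed that every $E$ is the field of values of an irreducible character: induce a faithful linear character of the cyclic group $C_c$, where $c=c(E)$, to $C_c\rtimes\Gal(\Q_c/E)$. This group has order $\Delta(E)$. In an arbitrary group it is clear that $c(\chi)$ divides $|G|$, but there is no evident relation between $|G|$ and the degree $[\Q_{c(\chi)}:\Q(\chi)]$. The following problem is posed in \cite{HNT26}.
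\end{pa}

\begin{prob}[Hung--Navarro--Tiep]\label{prob:main}
Assume $G$ is a finite group and $\chi\in\Irr(G)$. Does $\Delta(\chi)$ divide $|G|$?
\end{prob}

\begin{pa}
For solvable groups Cram \cite{Cra88} proved that $[\Q_{c(\chi)}:\Q(\chi)]$ divides $\chi(1)$, but this already fails for the alternating group $\mathfrak{A}_5$. The best result on Problem~\ref{prob:main} is \cite[Theorem E]{HNT26}. It gives a positive answer provided every finite simple group satisfies the inductive Feit condition of Boltje--Kleshchev--Navarro--Tiep \cite{BKNT25}. That condition has been verified for the alternating and sporadic groups and for some groups of Lie type of small rank \cite{BKNT25,Tap25}. To our knowledge it is open for every family of unbounded rank. We solve the problem without it, using the classification of finite simple groups.
\end{pa}

\begin{thm}\label{thm:main}
If $G$ is a finite group and $\chi\in\Irr(G)$, then $c(\chi)\,[\Q_{c(\chi)}:\Q(\chi)]$ divides $|G|$.
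\end{thm}

\begin{pa}
Taking direct products of the Fein--Gordon groups with cyclic groups, we obtain the following classification. Its second statement was obtained conditionally in \cite[Theorem E(b)]{HNT26}.
\end{pa}

\begin{cor}
An abelian number field $E$ is the field of values of an irreducible character of some group of order $n$ if and only if $\Delta(E)$ divides $n$. In particular, for a prime $\ell$, it occurs for some group whose order has $\ell$-part $\ell^b$ if and only if $\Delta(E)_\ell\leqslant\ell^b$.
\end{cor}

\begin{pa}
Our approach comes from the work of Schaeffer Fry--Taylor \cite{SFT18a,SFT18b} on principal $2$-blocks and Sylow normalisers. They study a Galois automorphism through the power map it induces on the semisimple element $s$ labelling a Lusztig series. They then locate the conjugate character by passing to a regular embedding and comparing multiplicities in Deligne--Lusztig characters. We apply this to the whole Galois stabiliser of a character. It acts on $\langle s\rangle$ through the normaliser of $\langle s\rangle$ in the dual group, and the dual group has the same order as the original one. This is where the divisibility comes from.

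Two difficulties remain. The first is that a character can be $r$-rational, for a prime $r$, while none of its extensions to some larger group is. We measure this by the $r$-adic valuations of the values of the extensions, and call a character \emph{$r$-flat} when it does not happen. This reduces Theorem~\ref{thm:main} to a single inequality for quasisimple groups, Theorem~\ref{thm:qs}. The second difficulty is that $s$ does not see the defining characteristic. This is handled by Proposition~\ref{prop:regular}.
\end{pa}

\begin{pa}
We borrow several other ideas. The first step of the reduction is Cram's argument \cite[Lemma 1.1]{Cra88}. Canonical Brauer induction was applied to conductors by Boltje--Navarro \cite{BN25}, and multiplicities prime to $\ell$ are used to control extensions by $\ell$-groups in \cite{BKNT25}. Gelfand--Graev characters and their generalisations are used to compute Galois actions in \cite{SFT18b}. The torus element in the proof of Proposition~\ref{prop:regular} is modelled on the $a$-data of Langlands--Shelstad \cite{LS87}.
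\end{pa}

\begin{pa}
In Section~\ref{sec:flat} we define flat characters and state Theorem~\ref{thm:qs}, and in Section~\ref{sec:red} we show that it implies Theorem~\ref{thm:main}. Section~\ref{sec:pairs} gives a criterion for Theorem~\ref{thm:qs} which applies when few primes are involved. In Section~\ref{sec:spor} we use it for the alternating groups, the sporadic groups and the exceptional covers. Section~\ref{sec:lie} contains our results on finite reductive groups, and the proof is completed in Sections~\ref{sec:odd} and~\ref{sec:two}.
\end{pa}

\section{Flat Characters}\label{sec:flat}

\begin{assumption}
For the rest of the paper $\ell$ is a fixed prime. We write $m_\ell=\ell^{\nu(m)}$ for the $\ell$-part of an integer $m$ and $\pi(m)$ for its set of prime divisors. The order of an element $x$ is $o(x)$.
\end{assumption}

\begin{pa}
We write $\cG=\Gal(\Q^{\mathrm{ab}}/\Q)=\prod_r I_r$, where $I_r\cong\Z_r^\times$ is the subgroup fixing all roots of unity of order prime to $r$. A character $\theta$ is \emph{$r$-rational} if it is fixed by $I_r$. We denote by $\Sigma_\theta$ the Sylow pro-$\ell$ subgroup of the stabiliser $\cG_\theta$. If $\Sigma\leqslant\cG$ is a pro-$\ell$ group and $R$ is a finite set of primes different from $\ell$, then $\Sigma[R]$ denotes the image of $\Sigma$ in $\prod_{r\in R}(\Z/r)^\times$. Only primes $r\equiv1\pmod\ell$ contribute to it. If $\ell\nmid m$ then the image of $\Sigma$ in $(\Z/m)^\times$ is isomorphic to $\Sigma[\pi(m)]$.

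Let $K_r$ be the completion of the maximal unramified extension of the $r$-adic numbers. We fix an embedding of $\overline{\Q}$ in an algebraic closure of $K_r$ and normalise the valuation $v_r$ by $v_r(r)=1$. An element of $\Q^{\mathrm{ab}}$ lies in $K_r$ if and only if it is fixed by $I_r$. The Brauer group of $K_r$ is trivial, so every $r$-rational character is afforded over $K_r$.
\end{pa}

\begin{pa}
Let $\theta\in\Irr(N)$ be afforded by $\rho:N\to\GL(V)$ and let $\alpha\in\Aut(N)_\theta$. We say $A\in\GL(V)$ \emph{implements} $\alpha$ if $A\rho(x)A^{-1}=\rho(\alpha(x))$ for all $x\in N$. Such an operator exists and is unique up to a scalar. Over an algebraically closed field it can be chosen of finite order.
\end{pa}

\begin{defn}
Let $\cA\leqslant\Aut(N)_\theta$ contain the inner automorphisms. We say $\theta$ is \emph{$r$-flat relative to $\cA$} if it is $r$-rational and $v_r(\tr A)\in\Z\cup\{\infty\}$ for every operator $A$ of finite order implementing an element of $\cA$. If $\cA$ is not mentioned then it is $\Aut(N)_\theta$.
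\end{defn}

\begin{pa}
Assume $\theta$ is $r$-rational and take $V$ to be a vector space over $K_r$. If $A\in\GL(V)$ implements $\alpha$, then we define the \emph{slope}
\[
\slope(\alpha)=v_r(\det A)/\theta(1)\in\Q/\Z.
\]
This is a homomorphism $\Aut(N)_\theta\to\Q/\Z$ which is trivial on inner automorphisms. Some power of $A$ is a scalar, so all eigenvalues of $A$ have the same valuation, and this valuation represents $\slope(\alpha)$.
\end{pa}

\begin{lem}\label{lem:slope}
Assume $\theta\in\Irr(N)$ is $r$-rational and let $\alpha\in\Aut(N)_\theta$.
\begin{enumerate}
\item The character $\theta$ is $r$-flat relative to $\cA$ if and only if the slope vanishes on $\cA$.
\item If $N\lhd M$ and $\theta$ has an $r$-rational extension to $M$, then the automorphisms induced by $M$ have slope $0$.
\item If $\alpha$ fixes a pair $(H,\lambda)$, with $\lambda$ an $r$-rational linear character of $H\leqslant N$, then $\langle\Res^N_H\theta,\lambda\rangle\slope(\alpha)=0$.
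\item If $\alpha$ fixes a virtual character $\Psi$ which vanishes on all $r$-singular elements, then $\langle\Psi,\theta\rangle\slope(\alpha)=0$. In particular, characters of $r$-defect zero are $r$-flat.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ and $A$ be defined over $K_r$. If a scalar multiple $aA$ has finite order then $v_r(a)$ represents $-\slope(\alpha)$. So does $v_r(\tr aA)$ when this trace is nonzero. As $\rho(N)$ spans $\End(V)$, some $A\rho(x)$ has nonzero trace. This proves (a). In (b) we can choose $A$ of finite order over $K_r$. For (c), take the determinant of $A$ on the $\lambda$-eigenspace of $H$ in $V$.

In (d), let $\mathcal{O}$ be the valuation ring of $K_r$. By linearity we may assume that $\Psi$ is the sum over an $\alpha$-orbit, of length $m$ say, of the character of a projective indecomposable $\mathcal{O}N$-module $P$. There is an $\mathcal{O}$-linear bijection $B:P\to P$ with $B(xu)=\alpha^m(x)B(u)$ for $x\in N$ and $u\in P$. Then $f\mapsto A^mfB^{-1}$ is a $K_r$-linear automorphism of $\Hom_{\mathcal{O}N}(P,V)$, a space of dimension $\langle\Psi,\theta\rangle/m$. Its $o(\alpha)$th power is the scalar $A^{m\,o(\alpha)}$ times composition with a module automorphism of $P$. The latter map preserves a lattice, so its determinant is a unit. Taking determinants gives (d).
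\end{proof}

\begin{pa}\label{pa:weight}
For $\theta\in\Irr(N)$ put $B_\theta=I_\ell\cap\cG_\theta$ and $d(\theta)=|I_\ell:B_\theta|_\ell$. We define the \emph{weight} $w(\theta)$, relative to $\cA$, as follows. If $\ell$ is odd then
\[
w(\theta)=\begin{cases}1&\text{if $\theta$ is $\ell$-flat,}\\ \ell\,d(\theta)&\text{otherwise.}\end{cases}
\]
If $\ell=2$ then
\[
w(\theta)=\begin{cases}1&\text{if $|N|$ is odd,}\\ 8\,d(\theta)&\text{if $|N|$ is even, $\theta$ is not $2$-flat and $B_\theta\not\leqslant1+4\Z_2$,}\\ 2\,d(\theta)&\text{otherwise.}\end{cases}
\]
\end{pa}

\begin{lem}\label{lem:weight}
Let $c=c(\theta)$. Then $\Delta(\theta)_\ell\leqslant w(\theta)\,|\Sigma_\theta[\pi(c)\setminus\{\ell\}]|$. Moreover, $w(\theta)\leqslant\max(\ell,c_\ell)$ if $\ell$ is odd and $w(\theta)\leqslant\max(8,2c_2)$ if $\ell=2$.
\end{lem}

\begin{proof}
Let $\overline{B}$ be the image of $B_\theta$ in $(\Z/c_\ell)^\times$. Projecting $\Gal(\Q_c/\Q(\theta))$ to $(\Z/c_{\ell'})^\times$ gives
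\[
\Delta(\theta)_\ell=c_\ell\,|\overline{B}|_\ell\,|\Sigma_\theta[\pi(c)\setminus\{\ell\}]|.
\]
The lemma is clear if $c_\ell=1$, so assume not. If $\ell$ is odd then $c_\ell=\ell\,d(\theta)$ and $|\overline{B}|_\ell=1$. If $\ell=2$ then $B_\theta\cap(1+4\Z_2)=1+c_2\Z_2$. Hence either $B_\theta\leqslant1+4\Z_2$, $|\overline{B}|=1$ and $c_2=2d(\theta)$, or $|\overline{B}|=2$ and $c_2=4d(\theta)$. In each case $c_\ell|\overline{B}|_\ell=w(\theta)$.
\end{proof}

\begin{pa}
For an irreducible character $\eta$ we denote by $R(\eta)$ the set of primes $r\equiv1\pmod\ell$ at which $\eta$ is not $r$-flat. It is finite by Lemma~\ref{lem:slope}(d). The following will be proved in Sections~\ref{sec:pairs} to~\ref{sec:two}.
\end{pa}

\begin{thm}\label{thm:qs}
If $X$ is a finite quasisimple group and $\eta\in\Irr(X)$ is faithful, then
\[
w(\eta)\,|\Sigma_\eta[R(\eta)]|\leqslant|X|_\ell.
\]
\end{thm}

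\section{Reducing to Quasisimple Groups}\label{sec:red}

\begin{lem}\label{lem:clifford}
Assume $N\lhd G$ and $\chi\in\Irr(G)$ lies over $\theta\in\Irr(N)$, with Clifford correspondent $\psi\in\Irr(G_\theta)$. Then $\Delta(\chi)$ divides $|G:G_\theta|\,\Delta(\psi)$.
\end{lem}

\begin{proof}
We have $\cG_\psi=\cG_\chi\cap\cG_\theta$, so $c(\chi)$ divides $c(\psi)$. If $\sigma\in\cG_\chi$ then $\theta^\sigma=\theta^g$ for some $g\in G$, and $g$ normalises $G_\theta$. This embeds $\cG_\chi/\cG_\psi$ in $N_G(G_\theta)/G_\theta$. Now $[\Q_{c(\chi)}:\Q(\chi)]$ divides $[\Q_{c(\psi)}:\Q(\chi)]=[\Q_{c(\psi)}:\Q(\psi)]\,|\cG_\chi:\cG_\psi|$.
\end{proof}

\begin{assumption}
Until Proposition~\ref{prop:red} we assume that $\chi\in\Irr(G)$ restricts homogeneously to every normal subgroup. We fix a chief series $1=N_0<N_1<\dots<N_m=G$ and let $\theta_i\in\Irr(N_i)$ lie under $\chi$. The flatness and weight of $\theta_i$ are taken relative to the automorphisms induced by $G$.
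\end{assumption}

\begin{pa}
Each $\theta_i$ is $G$-invariant and $\cG_\chi\leqslant\cG_{\theta_i}\leqslant\cG_{\theta_{i-1}}$. By \cite[6.18]{Isa76} each index $i\geqslant1$ has one of the following types.
\begin{itemize}
\item[(E)] $N_i/N_{i-1}$ is elementary abelian and $\theta_i$ extends $\theta_{i-1}$.
\item[(F)] $N_i/N_{i-1}$ is elementary abelian and $\theta_i$ is fully ramified over $\theta_{i-1}$. In this case $\cG_{\theta_i}=\cG_{\theta_{i-1}}$.
\item[(S)] $N_i/N_{i-1}\cong S^k$ with $S$ a nonabelian simple group.
\end{itemize}
\end{pa}

\begin{pa}\label{pa:typeS}
In type (S), let $\widehat{S}$ be the universal cover of $S$ and let $\widehat{N}$ be the fibre product of $N_i$ and $\widehat{S}^k$ over $S^k$. The group $\widehat{N}/N_{i-1}\cong\widehat{S}^k$ is perfect with trivial Schur multiplier, so $\theta_{i-1}$ has a unique extension $\widehat{\theta}$ to $\widehat{N}$. By Gallagher's theorem the inflation of $\theta_i$ is $\widehat{\theta}\varphi$ for a unique $\varphi\in\Irr(\widehat{S}^k)$. The group $G$ acts on $\widehat{N}$ and fixes $\widehat{\theta}$ and $\varphi$. Hence the $k$ factors of $\varphi$ are all $\Aut(\widehat{S})$-conjugate to one character $\eta_i\in\Irr(\widehat{S})$. By uniqueness,
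\[
\cG_{\theta_i}=\cG_{\theta_{i-1}}\cap\cG_{\eta_i}.
\]
Let $z_i$ be the $\ell$-part of the order of the central character of $\eta_i$. The central characters of $\widehat{\theta}$ and $\varphi$ on $Z(\widehat{S}^k)$ are inverse to each other. Thus $\Q(\theta_{i-1})=\Q(\widehat{\theta})$ and $\Q(\eta_i)$ both contain the $z_i$th roots of unity. If $\ell=2$ and $|N_{i-1}|$ is odd, then $\widehat{\theta}$ has odd degree and odd determinantal order, so $z_i=1$.
\end{pa}

\begin{lem}\label{lem:inherit}
Assume $\theta_{i-1}$ is $r$-flat. In types \textup{(E)} and \textup{(F)} assume that $r\nmid|N_i/N_{i-1}|$, and in type \textup{(S)} that $\eta_i$ is $r$-flat. Then $\theta_i$ is $r$-flat. In type \textup{(E)} the same conclusion holds for any $r$ for which $\theta_i$ is $r$-rational.
\end{lem}

\begin{proof}
In type (E) an operator implementing $g\in G$ on $N_i$ also implements it on $N_{i-1}$. So the condition on traces is inherited, which gives the last statement. Suppose $N_i/N_{i-1}$ has exponent $e\neq r$. The $I_r$-conjugates of $\theta_i$ are multiples of $\theta_i$ by linear characters of $N_i/N_{i-1}$. Hence a nonzero value $x$ of $\theta_i$ satisfies $x^e\in K_r$ and $v_r(x)\in\Z$. Every unit of $K_r$ has all its $e$th roots in $K_r$, so $x\in K_r$. Thus $\theta_i$ is $r$-rational.

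In the other types $r$-rationality is clear. The module affording $\theta_i$ is a tensor product $V\otimes V'$, where $V$ affords $\theta_{i-1}$ and $V'$ carries an irreducible projective representation $Q$ of $N_i/N_{i-1}$. An operator of finite order implementing $g$ can be written as $A\otimes A'$, with $A$ and $A'$ of finite order and $A$ implementing $g$ on $N_{i-1}$. It suffices to show that $v_r(\tr A')\in\Z\cup\{\infty\}$.

In type (F) the operators $Q(x)$ form a basis of $\End(V')$. Conjugation by $A'$ permutes the lines they span, as $g$ permutes $N_i/N_{i-1}$. On the fixed lines it acts by a linear character of $C=C_{N_i/N_{i-1}}(g)$. Therefore $|\tr A'|^2$ is $0$ or $|C|$, and the algebraic integer $\tr A'$ is zero or has valuation $0$.

In type (S) the space $V'$ affords $\varphi$, and $A'$ permutes its $k$ tensor factors. Up to a root of unity, $\tr A'$ is a product with one term for each cycle of this permutation. That term is the trace of an operator of finite order on a single tensor factor, implementing an automorphism of $\widehat{S}$. As $\eta_i$ is $r$-flat we are done.
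\end{proof}

\begin{lem}\label{lem:primes}
Assume $r\neq\ell$ divides $c(\chi)$ and $\Sigma_\chi[\{r\}]\neq1$. Then $r\in R(\eta_i)$ for some $i$ of type \textup{(S)}.
\end{lem}

\begin{proof}
We have $r\equiv1\pmod\ell$, so $r$ is odd. Suppose every $\eta_i$ is $r$-flat. We show by induction that every $\theta_i$ is $r$-flat, which contradicts $r\mid c(\chi)$. By Lemma~\ref{lem:inherit} we may assume $N_i/N_{i-1}$ is an $r$-group. Then $\theta_{i-1}$ has a unique $r$-rational extension $\theta^0$ to $N_i$, see \cite[6.30]{Isa76}. So $i$ has type (E) and $\theta_i=\theta^0\lambda$ for a unique linear character $\lambda$ of $N_i/N_{i-1}$. The group $\Sigma_\chi$ fixes $\theta_i$ and $\theta^0$, hence $\lambda$. As it moves the primitive $r$th roots of unity, $\lambda=1$. Thus $\theta_i$ is $r$-rational and Lemma~\ref{lem:inherit} applies.
\end{proof}

\begin{lem}\label{lem:growth}
We have $w(\theta_i)\leqslant w(\theta_{i-1})\,|N_i/N_{i-1}|_\ell$ in types \textup{(E)} and \textup{(F)}, and $w(\theta_i)\leqslant w(\theta_{i-1})\,w(\eta_i)/z_i$ in type \textup{(S)}.
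\end{lem}

\begin{proof}
Write $\theta=\theta_{i-1}$, $\theta'=\theta_i$, $\eta=\eta_i$ and $u=|N_i/N_{i-1}|$.

First let $N_i/N_{i-1}$ be an abelian $\ell'$-group. In type (E), $B_\theta$ acts on $\theta'$ through a homomorphism to the $\ell'$-group $\Irr(N_i/N_{i-1})$. So in both types $B_\theta$ and $B_{\theta'}$ have the same Sylow pro-$\ell$ subgroup. By Lemma~\ref{lem:inherit} we get $w(\theta')\leqslant w(\theta)$.

Next let $N_i/N_{i-1}$ be an $\ell$-group. Then $d(\theta')=d(\theta)$ in type (F). In type (E) we have $d(\theta')\leqslant u\,d(\theta)$, because $\theta$ has $u$ extensions. Suppose $\ell$ is odd. The claim is clear unless $\theta$ is $\ell$-flat. In that case $\theta'$ is the product of an $\ell$-rational character and a linear character of order dividing $\ell$, by \cite[6.30]{Isa76}, so $w(\theta')\leqslant\ell\leqslant u$.

Suppose $\ell=2$. If $|N_{i-1}|$ is odd then $\theta$ is $2$-flat and its canonical extension to $N_i$ is $2$-rational. Hence $i$ has type (E), $\theta'$ is $2$-rational and so $2$-flat, and $w(\theta')=2\leqslant u$. Now let $|N_{i-1}|$ be even. In type (F) we have $u\geqslant4$, so $w(\theta')\leqslant8d(\theta)\leqslant u\,w(\theta)$. In type (E) the claim can fail only if $w(\theta')=8d(\theta')$ and $w(\theta)=2d(\theta)$. Then $B_{\theta'}\not\leqslant1+4\Z_2$, so $\theta$ is $2$-flat. A nonzero value $x$ of $\theta'$ is cyclotomic and satisfies $x^2\in K_2$. Hence it lies in $\sqrt{e}\,K_2$ for some $e\in\{\pm1,\pm2\}$. We have $e\neq\pm2$ as $v_2(x)\in\Z$, and $e\neq-1$ as $B_{\theta'}$ moves $\sqrt{-1}$. So $\theta'$ is $2$-rational and therefore $2$-flat, a contradiction.

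Finally consider type (S), where $B_{\theta'}=B_\theta\cap B_\eta$. If $\ell$ is odd then $d(\theta')=\max(d(\theta),d(\eta))$, so $w(\theta')\leqslant\max(w(\theta),w(\eta))$ by Lemma~\ref{lem:inherit}. Both $w(\theta)$ and $w(\eta)$ are at least $z_i$ by \ref{pa:typeS}, and the claim follows. Let $\ell=2$. If $|N_{i-1}|$ is odd then $\theta$ is $2$-flat and $z_i=1$, and $w(\theta')\leqslant w(\eta)$ by Lemma~\ref{lem:inherit}. Assume $|N_{i-1}|$ is even. By \ref{pa:typeS} the groups $B_\theta$ and $B_\eta$ lie in a common subgroup of $I_2$ of index at least $z_i/2$, so
\[
d(\theta')\leqslant2\,d(\theta)\,d(\eta)/z_i.
\]
This suffices if $w(\theta')=2d(\theta')$. If $w(\theta')=8d(\theta')$ then neither $B_\theta$ nor $B_\eta$ lies in $1+4\Z_2$, and one of $\theta$, $\eta$ is not $2$-flat. Hence $w(\theta)w(\eta)\geqslant16\,d(\theta)d(\eta)$, which again suffices.
\end{proof}

\begin{prop}\label{prop:red}
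Theorem~\ref{thm:qs}, for all primes $\ell$, implies Theorem~\ref{thm:main}.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:clifford} and induction on $|G|$ we may make the assumption above. For $i$ of type (S), Theorem~\ref{thm:qs} applied to $\widehat{S}/\ker\eta_i$ gives
\[
w(\eta_i)\,|\Sigma_\chi[R(\eta_i)]|\leqslant z_i\,|S|_\ell\leqslant z_i\,|N_i/N_{i-1}|_\ell,
\]
since $\Sigma_\chi\leqslant\Sigma_{\eta_i}$. This also holds if $\eta_i$ is trivial, as $|S|$ is even. By Lemmas~\ref{lem:weight}, \ref{lem:primes} and~\ref{lem:growth},
\[
\Delta(\chi)_\ell\leqslant w(\theta_m)\prod_{i\text{ of type (S)}}|\Sigma_\chi[R(\eta_i)]|\leqslant\prod_{i=1}^m|N_i/N_{i-1}|_\ell=|G|_\ell.\qedhere
\]
\end{proof}

\section{Fixed Monomial Pairs}\label{sec:pairs}

\begin{assumption}
From now on $X\leqslant\GL(V)$ is a finite quasisimple irreducible linear group over $\overline{\Q}$, with character $\eta$. We put $S=X/Z(X)$, $\Sigma=\Sigma_\eta$ and $R=R(\eta)$.
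\end{assumption}

\begin{lem}\label{lem:overgroups}
Assume $\Out(X)_\eta$ has a normal $\ell$-complement. Then there are finite groups $X\leqslant X'\lhd Y\leqslant N_{\GL(V)}(X)$ such that $X'/X$ is an $\ell'$-group, $Y/X'$ is an $\ell$-group, $Y$ induces all of $\Aut(X)_\eta$, and $\Sigma$ fixes the character $\eta'$ of $X'$ on $V$. If $\Out(X)_\eta$ is a $2$-group then we can take $Y/X$ to be a $2$-group.
\end{lem}

\begin{proof}
The group $N=N_{\SL(V)}(X)$ is finite, contains $X$ and induces $\Aut(X)_\eta$. Each $A\in N$ can be written as $\sum_{x\in X}a_xx$ with $a_x\in\Q^{\mathrm{ab}}$. For $\sigma\in\Sigma$ put $A^\sigma=\sum\sigma(a_x)x$. As $\sigma$ fixes $\eta$ we have $\tr(A^\sigma x)=\sigma(\tr Ax)$ for all $x\in X$, so $A^\sigma$ is well defined. This gives an action of $\Sigma$ on $N$ by automorphisms, which is trivial on $X$. Hence $A^\sigma$ is a scalar multiple of $A$.

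The group $N/X$ is a central extension of $\Out(X)_\eta$, so it has a normal $\ell$-complement $M/X$. Let $X'/X=C_{M/X}(\Sigma)$. Since $\Sigma$ acts trivially modulo scalars, $X'$ is normal in $N$ and, by coprime action, induces the same automorphisms of $X$ as $M$. The map $(\sigma,A)\mapsto A^{-1}A^\sigma$ is a bimultiplicative map $\Sigma\times X'/X\to Z(X)$, so it is trivial. Thus $\Sigma$ fixes $\eta'$. Take $Y=X'P$ with $P$ a Sylow $\ell$-subgroup of $N$.

If $\Out(X)_\eta$ is a $2$-group, take instead $Y=XP$ with $P$ a Sylow $2$-subgroup of $N$. Put $X'=X$ if $\ell=2$ and $X'=Y$ if $\ell$ is odd. In the latter case $\Sigma$ fixes all roots of unity of $2$-power order. So for $A\in P$ the map $\sigma\mapsto A^{-1}A^\sigma$ is a homomorphism to a $2$-group, and is trivial.
\end{proof}

\begin{pa}
We fix groups as in Lemma~\ref{lem:overgroups} and put $\Gamma=\cG/\cG_{\eta'}$. A \emph{monomial pair} $(H,\lambda)$ consists of a subgroup $H\leqslant X'$ and a linear character $\lambda$ of $H$. Boltje's canonical induction formula \cite{Bol90} is an expression
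\[
\eta'=\sum a_{[H,\lambda]}\Ind_H^{X'}\lambda,\qquad a_{[H,\lambda]}\in\Z,
\]
where the sum runs over the $X'$-classes $[H,\lambda]$ of monomial pairs. The coefficients are given by an alternating sum, over chains of monomial pairs, of multiplicities in restrictions of $\eta'$; see \cite[\S2]{BN25}. In particular they are constant on the orbits of $Y\times\cG_{\eta'}$.
\end{pa}

\begin{lem}\label{lem:pair}
For each linear character $\xi$ of $\Gamma$ there is a monomial pair $(H,\lambda)$ such that:
\begin{enumerate}
\item the class $[H,\lambda]$ is fixed by $Y$ and by $\Sigma$;
\item $\langle\Res^{X'}_H\eta',\lambda\rangle$ is prime to $\ell$;
\item the image of $\cG_\lambda$ in $\Gamma$ is an $\ell'$-group contained in $\ker\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
For a virtual character $\varphi$ of $X'$ put $f(\varphi)=\sum_{\gamma\in\Gamma}\xi(\gamma)\langle\varphi,\eta'^\gamma\rangle$. Then $f(\eta')=1$, and $f$ is invariant under the pro-$\ell$ group $Y/X'\times\Sigma$. Apply $f$ to the induction formula and reduce modulo a prime ideal over $\ell$. Nontrivial orbits contribute nothing, so there is a pair satisfying (a) for which $f(\varphi)$ is nonzero modulo this ideal, where $\varphi=\Ind_H^{X'}\lambda$.

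If $\tau\in\cG_\lambda$ then $f(\varphi)=f(\varphi^\tau)=\xi(\tau)f(\varphi)$, so $\xi(\tau)=1$. The terms of $f(\varphi)$ are therefore constant on the cosets of the image of $\cG_\lambda$. Hence the order of this image divides $f(\varphi)$, and (c) follows. Finally some $\langle\varphi,\eta'^\gamma\rangle$ is prime to $\ell$. Replacing $\lambda$ by a Galois conjugate gives (b) and preserves (a) and (c).
\end{proof}

\begin{prop}\label{prop:few}
Let $R_0$ be the set of primes $r\in R\cup\{\ell\}$ for which the image of $I_r$ in $\Gamma$ is a nontrivial $\ell'$-group. Assume one of the following holds:
\begin{itemize}
\item $|R_0|\leqslant2$,
\item $\ell=2$ and $|R_0|\leqslant3$,
\item the groups $I_r$ with $r\in R_0$ all have the same image in $\Gamma$.
\end{itemize}
Then Theorem~\ref{thm:qs} holds for $\eta$, unless $\ell=2$ and a Sylow $2$-subgroup of $X$ is isomorphic to $\Sigma[R]$.
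\end{prop}

\begin{proof}
A finite group is not the union of two proper subgroups, nor of three subgroups of index at least $3$. Applying this to $\Irr(\Gamma)$, we find in each case a character $\xi$ which is nontrivial on $I_r$ for all $r\in R_0$. Let $(H,\lambda)$ be as in Lemma~\ref{lem:pair} and put $m=o(\lambda)$.

We claim that if $r\in R\cup\{\ell\}$ and $\lambda$ is $r$-rational, then $\eta$ is $r$-flat. By (c) and the choice of $\xi$, the character $\eta'$ is $r$-rational. By (a), each coset of $X'$ in $Y$ contains an element fixing $(H,\lambda)$. So by (b) and Lemma~\ref{lem:slope}(c), the slope of $\eta'$ on $Y$ is killed by an integer prime to $\ell$. It factors through the $\ell$-group $Y/X'$, so it vanishes. Every operator of finite order implementing an automorphism of $X$ is a root of unity times an element of $Y$. The claim follows. In particular $R\subseteq\pi(m)$.

By (a), the image of $\Sigma$ in $(\Z/m)^\times$ is a section of $N_{X'}(H)/H$. Also $m$ divides $|H|$. Writing $\overline{B}$ for the image of $\Sigma\cap I_\ell$ in $(\Z/m_\ell)^\times$, we obtain
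\[
m_\ell\,|\overline{B}|\,|\Sigma[R]|\leqslant|X'|_\ell=|X|_\ell.
\]
Suppose $\eta$ is not $\ell$-flat. By the claim $\ell\mid m$, and $4\mid m$ if $\ell=2$. By (c) the pro-$\ell$ group $1+m_\ell\Z_\ell$ fixes $\eta$, so $m_\ell\geqslant\ell\,d(\eta)$. If $\ell=2$ and $B_\eta\not\leqslant1+4\Z_2$, then $|\overline{B}|\geqslant2$ and $m_2=2d(\eta)|\overline{B}|\geqslant4d(\eta)$. In all cases $m_\ell|\overline{B}|\geqslant w(\eta)$, as required.

If $\eta$ is $\ell$-flat then $w(\eta)$ is $1$ for odd $\ell$ and $2$ for $\ell=2$. So the inequality can fail only if $\ell=2$ and $|\Sigma[R]|=|X|_2$. As $\Sigma[R]$ is a section of $X'$, it is then isomorphic to a Sylow $2$-subgroup of $X$.
\end{proof}

\section{Alternating Groups, Sporadic Groups and Exceptional Covers}\label{sec:spor}

\begin{pa}
We say $X$ is \emph{generic} if it is a quotient of a quasisimple group $\bG^F$, where $\bG$ is a simple simply connected algebraic group and $F$ is a Steinberg endomorphism. If $X$ is not generic, then either $S=\mathfrak{A}_n$ with $n\geqslant8$, or $S$ is $\mathfrak{A}_7$, a sporadic group or ${}^2\ty{F}_4(2)'$, or $X$ is an exceptional cover of a group of Lie type, see \cite[\S6.1]{GLS98}.
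\end{pa}

\begin{prop}\label{prop:spor}
Theorem~\ref{thm:qs} holds if $X$ is not generic.
\end{prop}

\begin{proof}
We first note that $\Out(X)$ is a $2$-group. The only cases where $\Out(S)$ is not a $2$-group are $\mathrm{PSL}_3(4)$, $\mathrm{PSU}_6(2)$, $\mathrm{P\Omega}_8^+(2)$, ${}^2\ty{B}_2(8)$ and ${}^2\ty{E}_6(2)$. There the outer automorphisms of order $3$ act fixed point freely on the exceptional multiplier, which is $C_4^2$ or $C_2^2$. As $Z(X)$ is cyclic, they do not act on $X$. So we may take $Y/X$ to be a $2$-group in Lemma~\ref{lem:overgroups}.

Let $S=\mathfrak{A}_n$ with $n\geqslant8$. The irreducible characters of $\mathfrak{A}_n$, $\mathfrak{S}_n$ and their double covers have fields of values of degree at most $2$, see \cite[2.5.13]{JK81} and \cite[Chapter 8]{HH92}. If $\ell=2$ then $X'=X$, so $R_0$ is empty. If $\ell$ is odd then the values of $\eta'$ are, up to roots of unity of $2$-power order, values of one such character. Hence $\prod_{r\neq2}I_r$ has image of order at most $2$ in $\Gamma$. In both cases Proposition~\ref{prop:few} applies.

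For the remaining groups we read from \cite{Atlas} that $S$ has no element of order $rr'$ with $7\leqslant r<r'$ primes, except for $rr'=7\cdot17$ in the Monster. Suppose $r,r'\geqslant7$ are distinct primes in $R_0\setminus\{\ell\}$, and choose $\tau\in I_r$ and $\tau'\in I_{r'}$ moving $\eta'$. The virtual character $\eta'-\eta'^{\tau}-\eta'^{\tau'}+\eta'^{\tau\tau'}$ is nonzero, and it vanishes on all elements whose order is not divisible by $rr'$. Hence $S$ is the Monster and $17\in R_0\setminus\{\ell\}$. This forces $\ell=2$. But $17^2\nmid|S|$, so $I_{17}$ acts through a $2$-group, a contradiction.

So $R_0\setminus\{\ell\}$ contains at most one prime $r\geqslant7$. If $\ell$ is odd then every prime in $R$ is at least $7$, so $|R_0|\leqslant2$. If $\ell=2$ then $2\notin R_0$, because $I_2$ is a pro-$2$ group, so $|R_0|\leqslant3$. Again Proposition~\ref{prop:few} applies.

By Walter's theorem \cite{Wal69}, the only group here with abelian Sylow $2$-subgroups is $\ty{J}_1$. It has no outer automorphisms and its irreducible characters have conductor $1$, $5$ or $19$. So $\Sigma[R]$ is cyclic, and the exception in Proposition~\ref{prop:few} does not occur.
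\end{proof}

\section{The Galois Action on Lusztig Series}\label{sec:lie}

\begin{assumption}
From now on $X$ is a quotient of the quasisimple group $G=\bG^F$. Here $\bG$ is simple and simply connected of rank $n$ over $\overline{\F}_p$, with Weyl group $W$. If $F$ is a Frobenius endomorphism then it defines an $\F_q$-structure. We regard $\eta$ as a character of $G$.
\end{assumption}

\begin{pa}\label{pa:facts}
Let $(\bG^\star,F)$ be dual to $(\bG,F)$, with $G^\star=\bG^{\star F}$. Let $\bG\hookrightarrow\wt{\bG}$ be a regular embedding, with $\wt{G}=\wt{\bG}^F$. We fix a semisimple element $s\in G^\star$ such that $\eta$ lies in the rational Lusztig series $\cE(G,s)$, and we put $A(s)=C_{\bG^\star}(s)/C^\circ_{\bG^\star}(s)$. We use the following standard facts, for which see \cite{Bon05,Bon06,GM20}.
\begin{enumerate}
\item Restriction from $\wt{G}$ to $G$ is multiplicity free, and the length of the $\wt{G}$-orbit of $\eta$ divides $|A(s)^F|$. For each $F$-fixed preimage $\wt{s}$ of $s$ in the dual of $\wt{\bG}$, some $\wt{\eta}\in\cE(\wt{G},\wt{s})$ lies over $\eta$.
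\item Let $\widehat{s}$ be a lift of $s$ to the simply connected cover of $\bG^\star$. Then $A(s)$ is $F$-equivariantly isomorphic to the group of central elements $z$ for which $\widehat{s}z$ is conjugate to $\widehat{s}$. Its exponent divides $o(s)$.
\item The degree $\eta(1)$ is divisible by $|G^\star:C_{G^\star}(s)|_{p'}$.
\item There is an isomorphism $G^\star/O^{p'}(G^\star)\to\Irr(Z(G))$ sending $s$ to the central character of $\eta$. We have $G^\star=O^{p'}(G^\star)\bT^{\star F}$ for each $F$-stable maximal torus $\bT^\star\leqslant\bG^\star$.
\end{enumerate}
We put $X^\star=\langle s\rangle O^{p'}(G^\star)$. As $|G|=|G^\star|$ and $\eta$ is faithful on $X$, it follows from (d) that $|X^\star|=|X|$. We call a semisimple element \emph{regular} if its connected centraliser is a torus.
\end{pa}

\begin{lem}\label{lem:automiser}
Let $t$ be a power of $s$ and let $\Sigma_t$ be the image of $\Sigma$ in $\Aut\langle t\rangle=(\Z/o(t))^\times$.
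\begin{enumerate}
\item The integer $|\Sigma_t|\,|C_{X^\star}(t)|$ divides $|X|$, and $\Sigma_t$ is a section of $W$.
\item Assume $\ell=2$. Then $\nu(|\Sigma_t|)\leqslant n$, and $\nu(|\Sigma_t|)\leqslant n-1$ if $t$ is not regular. Moreover, $\nu(|\Sigma_t|)$ is at most $\lfloor(n+1)/2\rfloor$ in type $\ty{A}_n$, at most $2$ for ${}^3\ty{D}_4$, and at most $1$ for ${}^2\ty{G}_2$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\sigma\in\cG$ raises the $|G|$th roots of unity to the $k$th power, then $\cE(G,s)^\sigma=\cE(G,s^k)$, see \cite[3.4]{SFT18b}. This holds for every $F$, since the Green functions in the character formula are rational. If $\sigma\in\Sigma$ then $s^k$ is therefore $G^\star$-conjugate to $s$. So $\Sigma_t$ is a subgroup of $N_{G^\star}(\langle t\rangle)/C_{G^\star}(t)$, which is isomorphic to $N_{X^\star}(\langle t\rangle)/C_{X^\star}(t)$ by \ref{pa:facts}(d). The Weyl group controls conjugacy in a maximal torus containing $t$. Hence $\Sigma_t$ is induced by a subgroup of the stabiliser $W_1$ of $\langle t\rangle$ in $W$. This proves (a).

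By \cite{KP89}, an abelian quotient of a $2$-subgroup of $\mathfrak{S}_m$ has order at most $2^{m/2}$. This gives the bound in type $\ty{A}_n$. Every finite $2$-subgroup of $\GL_m(\Q)$ is conjugate into $C_2\wr\mathfrak{S}_m$, see \cite[\S1]{Ser07}, and so embeds in $\mathfrak{S}_{2m}$. This gives the bound $n$. The Weyl group of $C^\circ_{\bG^\star}(t)$ fixes $t$. So we may replace $W_1$ by the stabiliser in $W_1$ of a positive system of roots of $C^\circ_{\bG^\star}(t)$. If $t$ is not regular, this group fixes the nonzero sum of these roots and embeds in $\GL_{n-1}(\Q)$.

Finally, let $\bT^\star$ be a maximally split torus of $C^\circ_{\bG^\star}(t)$. By the Frattini argument $\Sigma_t$ is a section of $N_{G^\star}(\bT^\star)/\bT^{\star F}$. For ${}^3\ty{D}_4$ a Sylow $2$-subgroup of this group is $C_2^2$, $C_4$ or $Q_8$, see \cite{DM87}. For ${}^2\ty{G}_2$ the group has order $2$ or $6$.
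\end{proof}

\begin{lem}\label{lem:good}
Assume $r\neq p$ is an odd prime which is good for $\bG$ and does not divide $o(s)$. Then $\eta$ is $r$-flat.
\end{lem}

\begin{proof}
Let $\cE(G,r')$ be the union of the series labelled by $r'$-elements. It is stable under $\cG$ and $\Aut(G)$. Suppose first that $r\nmid|Z(\bG)|$. Then the restrictions of the members of $\cE(G,r')$ to the $r$-regular elements form a $\Z$-basis of the lattice of virtual Brauer characters. This is the theorem of Geck--Hiss and Geck \cite{GH91,Gec93}; see also \cite[14.4]{CE04} and, for the Suzuki and Ree groups, \cite{Bur79,His91,Him11}. The group $I_r$ fixes these restrictions, so $\eta$ is $r$-rational. By duality there is a unique virtual character $\Psi$, vanishing on $r$-singular elements, which has scalar product $1$ with $\eta$ and $0$ with the rest of $\cE(G,r')$. It is fixed by $\Aut(G)_\eta$, so $\eta$ is $r$-flat by Lemma~\ref{lem:slope}.

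If $r$ divides $|Z(\bG)|$ then $\bG$ has type $\ty{A}$. Let $\bG_1$ be the quotient of $\bG$ by the $r$-part of its centre, and put $G_1=\bG_1^F$. The image of $G$ is normal in $G_1$ and the quotient is a cyclic $r$-group. A character of $r'$-order of a maximal torus of $G$ comes from such a character for $G_1$. So $\eta$ is a constituent of the pullback of some $\eta_1\in\cE(G_1,r')$. By \ref{pa:facts}(a),(b) the character $\eta$ is $G_1$-invariant, so it equals this pullback. All extensions of $\eta$ to $G_1$ agree on $r$-regular elements. Hence $\eta_1$ is the only one in the basic set $\cE(G_1,r')$. Every automorphism of $G$ fixing $\eta$ thus gives an automorphism of $G_1$ fixing $\eta_1$. The first paragraph shows that $\eta_1$ is flat relative to these automorphisms, so $\eta$ is $r$-flat.
\end{proof}

\begin{pa}
The next lemma is proved by the twisting argument of \cite[\S5]{SFT18a}.
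\end{pa}

\begin{lem}\label{lem:level}
Assume $\bG$ has type $\ty{A}$, $\ty{B}$, $\ty{C}$ or $\ty{D}$, that $F$ is a Frobenius endomorphism, and that $\ell\neq p$ is odd. Then $w(\eta)\leqslant o(s)_\ell\,|A(s)^F|_\ell$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:good} we may assume $\ell\mid o(s)$. Let $\tau\in B=1+o(s)_\ell\Z_\ell\leqslant I_\ell$ raise the $|\wt{G}|$th roots of unity to the $k$th power. Then $s^k=s$, so $\wt{s}^k=\wt{s}z$ with $z$ central. Let $\widehat{z}$ be the corresponding linear character of $\wt{G}/G$. For each torus $\wt{\bT}^\star$ containing $\wt{s}$ we have
\[
R_{\wt{\bT}^\star}^{\wt{\bG}}(\wt{s})^\tau=R_{\wt{\bT}^\star}^{\wt{\bG}}(\wt{s}z)=R_{\wt{\bT}^\star}^{\wt{\bG}}(\wt{s})\otimes\widehat{z}.
\]
So $\wt{\eta}^\tau\otimes\widehat{z}^{-1}$ and $\wt{\eta}$ lie in $\cE(\wt{G},\wt{s})$ and have the same multiplicities in all Deligne--Lusztig characters. The centraliser of $\wt{s}$ has only components of classical type, so these multiplicities determine the character, see \cite[6.3]{DM90}. (The unipotent characters of ${}^3\ty{D}_4(q)$ are already separated by their degrees.) Hence $\wt{\eta}^\tau=\wt{\eta}\otimes\widehat{z}$.

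Thus $B$ acts on the $\wt{G}$-orbit of $\eta$. It commutes with $\wt{G}$, so its orbits have equal length, and this length divides $|A(s)^F|$. Therefore $\ell\,d(\eta)\leqslant o(s)_\ell|A(s)^F|_\ell$.
\end{proof}

\begin{prop}\label{prop:regular}
Assume $p$ is odd and good for $\bG$. If the $2'$-part of $s$ is regular, then $\eta$ is $p$-flat.
\end{prop}

\begin{proof}
By \ref{pa:facts}(b) the group $A(s)\leqslant A(s_{2'})$ has odd order, so $|\wt{G}:\wt{G}_\eta|$ is odd. As $\wt{s}$ is regular, $\wt{\eta}=\pm R_{\wt{\bT}}^{\wt{\bG}}(\theta)$ for some $F$-stable maximal torus $\wt{\bT}$ and $\theta\in\Irr(\wt{\bT}^F)$. In particular $\wt{\eta}$ is $p$-rational, and it occurs exactly once in the Gelfand--Graev character of $\wt{G}$.

\emph{Step 1: notation.} Fix a pinning of $\bG$ such that $F$ is the product of $F_p^f$ and a graph automorphism, where $F_p$ is the standard Frobenius and $q=p^f$. Let $D$ be generated by $F_p$ and the graph automorphisms commuting with $F$. We choose $\wt{\bG}$ so that $D$ acts on it, see \cite[\S2]{MS16}. Then $\Aut(G)$ is induced by $\wt{G}\rtimes D$. Let $U$ be the standard Sylow $p$-subgroup of $G$. Define $\psi\in\Irr(U)$ by summing the coordinates at the simple roots, taking the trace from $\F_q$ to $\F_p$, and applying a nontrivial character of $\F_p$. Then $\psi$ is $D$-invariant and $\Ind_U^{\wt{G}}\psi$ is the Gelfand--Graev character. Replacing $\eta$ by a $\wt{G}$-conjugate, we may assume it is the unique constituent of $\Res^{\wt{G}}_G\wt{\eta}$ whose restriction to $U$ contains $\psi$.

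Let $k$ generate $\F_p^\times$ and let $\kappa^2=k$, so that $\kappa^p=-\kappa$. Put
\[
y_0=\prod_{a>0}a^\vee(\kappa),\qquad\varepsilon=\prod_{a>0}a^\vee(-1),
\]
where the products run over the positive roots. Each simple root takes the value $k$ at $y_0$. The element $\varepsilon$ is central, so it is given by the same formula in every maximal torus. Graph automorphisms fix $y_0$, and $F_p(y_0)=\varepsilon y_0$. By Lang's theorem there is $\zeta\in Z(\wt{\bG})$ with $F(\zeta)=\varepsilon^f\zeta$. Then $x_0=y_0\zeta\in\wt{G}$ and $\psi(x_0ux_0^{-1})=\psi(u)^k$ for $u\in U$. We have $x_0^2\in GZ(\wt{G})$ and $|\wt{G}:\wt{G}_\eta|$ is odd, so $x_0\in\wt{G}_\eta$.

\emph{Step 2: reduction to a commutator.} By Step 1, the restriction of $\eta$ to $U$ contains every Galois conjugate of $\psi$. Hence $\eta$ is $p$-rational. So is the Clifford correspondent $\eta_0\in\Irr(\wt{G}_\eta)$ of $\wt{\eta}$, which extends $\eta$. An element of $D$ stabilising the $\wt{G}$-orbit of $\eta$ fixes $\eta$, because it fixes $\psi$. So $\Aut(G)_\eta$ is generated by $\wt{G}_\eta$ and $D_\eta$. By Lemma~\ref{lem:slope} it suffices to show that each $\delta\in D_\eta$ has slope $0$.

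Let $\rho$ afford $\eta_0$ over $K_p$, and let $A$ be an operator over $K_p$ implementing $\delta$ on $G$. There is a linear character $\lambda$ of $\wt{G}/G$ such that $A\rho(x)A^{-1}=\lambda(x)\rho(\delta(x))$ for all $x\in\wt{G}_\eta$. The element $z=\delta(x_0)x_0^{-1}$ lies in $Z(\wt{G})$, so
\[
A\rho(x_0)A^{-1}=\lambda(x_0)\theta(z)\rho(x_0).
\]
We will show that $\lambda(x_0)\theta(z)=1$. Given this, $A$ has the same eigenvalue on the $\psi^j$-eigenlines of $U$ for all $j\in\F_p^\times$, since $\rho(x_0)$ permutes these lines transitively. They are the Galois conjugates of one line over $K_p$. So this eigenvalue lies in $K_p$, and $\slope(\delta)=0$.

\emph{Step 3: moving to the torus.} We have $\wt{\eta}=\lambda\cdot(\wt{\eta}\circ\delta)$. By the orthogonality relations for Deligne--Lusztig characters, there is a composite $\alpha$ of $\delta$ with an inner automorphism of $\wt{G}$ which stabilises $\wt{\bT}$ and satisfies $\theta=\lambda\cdot(\theta\circ\alpha)$ on $\wt{\bT}^F$. Put $\bT=\wt{\bT}\cap\bG$ and let $\Theta$ be the group of permutations of $\bT$ generated by the commuting maps $F$ and $\alpha$. It fixes the restriction of $\theta$ to $\bT^F$. It permutes the roots of $\bT$, and there is a homomorphism $e:\Theta\to\Z$, with $e(F)=f$, such that
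\[
\gamma(a^\vee(c))=(\gamma a)^\vee\bigl(c^{\,p^{e(\gamma)}}\bigr)\qquad(\gamma\in\Theta,\ c\in\overline{\F}_p^\times).
\]
In Step 4 we construct $y\in\bT$ with $\gamma(y)=\varepsilon^{e(\gamma)}y$ for all $\gamma\in\Theta$. Then $x=y\zeta$ lies in $\wt{\bT}^F\cap Gx_0$, and $\alpha(x)x^{-1}=\varepsilon^{e(\alpha)}\delta(\zeta)\zeta^{-1}=z$. Thus $\theta(x)=\lambda(x)\theta(xz)$, which gives $\lambda(x_0)\theta(z)=1$.

\emph{Step 4: construction of $y$.} Let $a$ be a root of $\bT$ and let $\Theta_a$ be the stabiliser of $\{\pm a\}$. Each $\gamma\in\Theta_a$ sends $a^\vee(c)$ to $a^\vee(c^{m(\gamma)})$, where $m(\gamma)=\pm p^{e(\gamma)}$. Suppose $m(\gamma)=-1$. Then $\gamma$ is an automorphism of the algebraic group $\bT$ which commutes with $F$ and sends $a^\vee$ to $-a^\vee$. View $\theta$ as a character of the cocharacter lattice $Y(\bT)$, using $\bT^F\cong Y(\bT)/(F-1)Y(\bT)$. It is $\gamma$-invariant, so $\theta(a^\vee)=\pm1$. By duality the root $a^\vee$ of $\bG^\star$ takes the value $\pm1$ at $s$, hence the value $1$ at $s_{2'}$. This contradicts regularity.

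So $m(\Theta_a)$ is a torsion free subgroup of $\pm p^{\Z}$. It is nontrivial, as $\Theta_a$ contains a power of $F$. Hence it is generated by some $m=\pm p^j$ with $j>0$. Choose $c_a\in\overline{\F}_p^\times$ with $c_a^{m-1}=(-1)^j$. Then
\[
\gamma(a^\vee(c_a))=a^\vee\bigl((-1)^{e(\gamma)}c_a\bigr)\qquad(\gamma\in\Theta_a).
\]
Make this choice for one $a$ in each $\Theta$-orbit of pairs $\{\pm a\}$. If $\{\pm b\}=\{\pm\gamma a\}$ with $\gamma\in\Theta$, put $y_{\pm b}=\gamma\bigl(a^\vee((-1)^{e(\gamma)}c_a)\bigr)$. By the last displayed formula this does not depend on $\gamma$. For all $\gamma\in\Theta$ and all $b$ we then have
\[
\gamma(y_{\pm b})=y_{\pm\gamma b}\cdot(\gamma b)^\vee(-1)^{e(\gamma)}.
\]
The product $y$ of the $y_{\pm b}$ over all pairs $\{\pm b\}$ has the required property.
\end{proof}

\section{Odd Primes}\label{sec:odd}

\begin{assumption}
In this section $\ell$ is odd and $t$ is the $\{2,\ell\}'$-part of $s$.
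\end{assumption}

\begin{prop}\label{prop:odd}
Theorem~\ref{thm:qs} holds if $X$ is generic and $\ell$ is odd.
\end{prop}

\begin{proof}
The primes in $R$ are at least $7$, so they are good for $\bG$. By Lemma~\ref{lem:good} we have $R\subseteq\pi(o(t))\cup\{p\}$. Hence $|\Sigma[R]|\leqslant|\Sigma_t|$ if $p\notin R$, and $|\Sigma[R]|\leqslant|\Sigma_t|(p-1)_\ell$ in any case.

First assume $\ell=p$, so that $p\notin R$. Let $N$ be the number of positive roots, $h\leqslant N+1$ the Coxeter number, and $d_1,\dots,d_n$ the degrees of $W$. We have $|W|=\prod d_i$ and $N=\sum(d_i-1)$. As $\nu(d_i)\leqslant(d_i-1)/2$, Lemma~\ref{lem:automiser} gives $\nu(|\Sigma_t|)\leqslant\lfloor N/2\rfloor$. A unipotent element has order at most $p^{\lceil\log_ph\rceil}$, see \cite{Tes95}. So $\nu(w(\eta))\leqslant\lceil\log_3(N+1)\rceil\leqslant\lceil N/2\rceil$ by Lemma~\ref{lem:weight}. Since $\nu(|X|)\geqslant N$ we are done.

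Next assume $\ell\neq p$ and $p\notin R$. By Lemma~\ref{lem:automiser} it suffices to show that $w(\eta)\leqslant|C_{X^\star}(t)|_\ell$. Consider the $\ell$-block of $X$ containing $\eta$, with defect group $P$. By the theorem of Brou\'e--Michel \cite[9.12]{CE04}, each character in the block lies in a series $\cE(G,s')$ with $s'_{\ell'}=s_{\ell'}$. By \ref{pa:facts}(c) its degree is divisible by $|G^\star:C_{G^\star}(t)|_\ell=|X|_\ell/|C_{X^\star}(t)|_\ell$. So $|P|\leqslant|C_{X^\star}(t)|_\ell$. If $P=1$ then $\eta$ is $\ell$-flat and $w(\eta)=1$. Otherwise $w(\eta)\leqslant|P|$ by Lemma~\ref{lem:weight}, because $\eta$ vanishes on elements whose $\ell$-part is not conjugate into $P$.

Finally assume $p\in R$. Then $p\geqslant7$ and $\ell\mid p-1$, so $F$ is a Frobenius endomorphism. Suppose $\bG$ has classical type and put $s'=s_{2'}$. By Proposition~\ref{prop:regular} the group $\bL=C^\circ_{\bG^\star}(s')$ is not a torus. Hence $J=O^{p'}(\bL^F)$ has a section $\mathrm{PSL}_2(p)$, and $(p-1)_\ell$ divides $|J/Z(J)|$. By \ref{pa:facts}(d) we have $|C_{X^\star}(s')|=|A(s')^F|\,|\bL^F\cap X^\star|$, and $\bL^F\cap X^\star$ contains $\langle s'\rangle J$. Taking $2'$-parts in \ref{pa:facts}(b) shows that the odd part of $A(s)^F$ embeds in $A(s')^F$. So by Lemma~\ref{lem:level},
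\[
|C_{X^\star}(t)|_\ell\geqslant|C_{X^\star}(s')|_\ell\geqslant|A(s)^F|_\ell\,o(s)_\ell\,(p-1)_\ell\geqslant w(\eta)\,(p-1)_\ell.
\]
Lemma~\ref{lem:automiser} now gives the result.

Suppose $\bG$ has exceptional type. Put $a=\nu(q-1)\geqslant1$ and let $\ell^e$ be the exponent of a Sylow $\ell$-subgroup of $G$. As $w(\eta)\leqslant\ell^e$, it suffices to show that
\[
\nu(|S|)\geqslant\nu(|\Sigma_t|)+a+e.
\]
If $F$ is split then $\nu(|S|)=na+\nu(|W|)-\nu(|Z(G)|)$. Each maximal torus of $G$ has exponent dividing $q^m-1$, where $m$ is the order of an element of $W$. Thus $e\leqslant a+1$ in type $\ty{F}_4$ and $e\leqslant a+2$ in type $\ty{E}_n$. In type $\ty{G}_2$ the exponents divide $q^2-1$ or $q^2\pm q+1$, so $e=a$. In each case the inequality follows from $|\Sigma_t|\leqslant|W|_\ell$.

If $G={}^2\ty{E}_6(q)$ then its subgroup $\ty{F}_4(q)$ has index $q^{12}(q^5+1)(q^9+1)$, which is prime to $\ell$. So $e\leqslant a+1$ and $\nu(|S|)=4a+\nu(|W(\ty{F}_4)|)$. We have $|W|=2^7\cdot3^4\cdot5$ and $|W(\ty{F}_4)|=2^7\cdot3^2$, and the Sylow $3$-subgroups of $W$ are nonabelian. As $\Sigma_t$ is abelian, $\nu(|\Sigma_t|)\leqslant\nu(|W(\ty{F}_4)|)+1$. The inequality follows.
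\end{proof}

\section{The Prime $2$}\label{sec:two}

\begin{assumption}
In this section $\ell=2$ and $t$ is the $2'$-part of $s$.
\end{assumption}

\begin{pa}\label{pa:two}
By Lemma~\ref{lem:good}, each prime in $R$ divides $o(t)$, or equals $p$, or is an odd bad prime for $\bG$. Put $\epsilon=1$ if $p\in R$ and $p$ is good, and $\epsilon=0$ otherwise. If $\epsilon=1$ then $t$ is not regular, by Proposition~\ref{prop:regular}. So Lemma~\ref{lem:automiser} gives
\begin{equation}\label{eq:two}
\nu(|\Sigma_t|)\leqslant n-\epsilon\qquad\text{and}\qquad\nu(|\Sigma[R]|)\leqslant\nu(|\Sigma_t|)+\epsilon\,\nu(p-1)+\beta.
\end{equation}
Here $\beta=\sum\nu(r-1)$, summed over the odd bad primes $r$. Thus $\beta=0$ in classical types, $\beta=3$ in type $\ty{E}_8$, and $\beta=1$ otherwise.
\end{pa}

\begin{prop}\label{prop:small}
Theorem~\ref{thm:qs} holds if $\ell=2$ and either $n\leqslant3$ or $G={}^3\ty{D}_4(q)$.
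\end{prop}

\begin{proof}
The group $\Out(S)$ has a cyclic normal subgroup with abelian quotient, see \cite[2.5.12]{GLS98}. So it has a normal $2$-complement and Lemma~\ref{lem:overgroups} applies. If $r\in R_0$ then $r$ is odd and the element $-1\in I_r$ fixes $\eta$, so it lies in $\Sigma$. Hence at most $\nu(|\Sigma_t|)$ primes in $R_0$ divide $o(t)$. By \eqref{eq:two} we get $|R_0|\leqslant n$ in classical types and $|R_0|\leqslant3$ in type $\ty{G}_2$. For ${}^3\ty{D}_4(q)$, Lemma~\ref{lem:automiser} gives $|R_0|\leqslant2+\epsilon$. So $|R_0|\leqslant3$ in all cases.

By Proposition~\ref{prop:few} it remains to show that $\Sigma[R]$ is not isomorphic to a Sylow $2$-subgroup of $X$. If it is, then $G$ has type $\ty{A}_1$ or ${}^2\ty{G}_2$ by \cite{Wal69}. In type $\ty{A}_1$, \eqref{eq:two} shows that $\Sigma[R]$ has order at most $2$ or embeds in $\F_p^\times$. So it is cyclic, which a Sylow $2$-subgroup of $X$ is not. In type ${}^2\ty{G}_2$ we have $|\Sigma[R]|\leqslant2|\Sigma_t|\leqslant4<|X|_2$.
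\end{proof}

\begin{lem}\label{lem:exponent}
Assume $p$ is odd and $n\geqslant4$. Every $2$-element $x\in G$ satisfies $\nu(o(x))\leqslant\nu(q^2-1)-1+\lfloor\log_2n\rfloor$.
\end{lem}

\begin{proof}
The element $x$ lies in $\bT^F\cong Y(\bT)/(F-1)Y(\bT)$ for some $F$-stable maximal torus $\bT$. On $Y(\bT)$ we have $F=q\phi^{-1}$ with $\phi$ of finite order. So $o(x)$ divides $\mu(q)$, where $\mu$ is the minimal polynomial of $\phi$. This is a product of distinct cyclotomic polynomials $\Phi_j$ and has degree at most $n$. The integer $\Phi_j(q)$ is odd unless $j$ is a power of $2$, and $\nu(\Phi_j(q))=1$ for $j=4,8,\dots$. Suppose $\mu$ has $k$ factors of the latter kind. Their total degree is at least $2^{k+1}-2$. If $\Phi_1\Phi_2$ divides $\mu$, then $2^{k+1}\leqslant n$ and $\nu(\mu(q))=\nu(q^2-1)+k$. Otherwise $2^k\leqslant n$ and $\nu(\mu(q))\leqslant\nu(q^2-1)-1+k$.
\end{proof}

\begin{prop}\label{prop:large}
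Theorem~\ref{thm:qs} holds if $\ell=2$, $n\geqslant4$ and $G\neq{}^3\ty{D}_4(q)$.
\end{prop}

\begin{proof}
First let $p=2$, and let $h\geqslant5$ be the Coxeter number. There are $nh/2$ positive roots, so $\nu(|S|)\geqslant nh/2\geqslant n+2h-4$. By \cite{Tes95} and Lemma~\ref{lem:weight} we have $\nu(w(\eta))\leqslant1+\lceil\log_2h\rceil$, and by \eqref{eq:two} we have $\nu(|\Sigma[R]|)\leqslant n+\beta$. The inequality $2h-4\geqslant\beta+1+\lceil\log_2h\rceil$ holds, because $h\geqslant12$ whenever $\beta\neq0$.

Now let $p$ be odd, and put $b=\nu(q^2-1)\geqslant3$ and $L=\lfloor\log_2n\rfloor$. By Lemmas~\ref{lem:weight} and~\ref{lem:exponent} we have $\nu(w(\eta))\leqslant b+L$. Also $\nu(p-1)\leqslant b-1$. So by \eqref{eq:two} it suffices to show that
\[
\nu(|S|)\geqslant2b+n-2+L+\beta.
\]
We use that $\nu(q^{2i}-1)=b+\nu(i)$.

In types $\ty{B}_n$, $\ty{C}_n$ and $\ty{D}_n$, the order $|S|$ is divisible by $\prod_{i=1}^{n-1}(q^{2i}-1)$. So $\nu(|S|)\geqslant(n-1)b+1\geqslant2b+3n-8$, which suffices as $2n-6\geqslant L$.

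In types $\ty{F}_4$, $\ty{E}_6$ and $\ty{E}_7$, the order $|S|$ is divisible by $|\ty{F}_4(q)|$. So $\nu(|S|)\geqslant4b+3\geqslant2b+9$, while $n-2+L+\beta\leqslant8$. In type $\ty{E}_8$ we have $\nu(|S|)\geqslant8b\geqslant2b+18$, while $n-2+L+\beta=12$.

In type $\ty{A}_n$ put $k=\lfloor(n+1)/2\rfloor$. By Lemma~\ref{lem:automiser} it is enough to show that $\nu(|S|)\geqslant2b+k-1+L$. We have $|G|_{p'}=\prod_{i=2}^{n+1}(q^i-(\pm1)^i)$. The $k$ even values of $i$ contribute $kb+\nu(k!)$. Each of the other $n-k$ factors is divisible by $q\mp1$, and $|Z(G)|=\gcd(n+1,q\mp1)$. If $n=4$ then $|Z(G)|$ is odd and $\nu(|S|)\geqslant2b+3$, as required. If $n\geqslant5$ then $k\geqslant3$ and $\nu(k!)\geqslant L-1$, so
\[
\nu(|S|)\geqslant kb+\nu(k!)+k-2\geqslant2b+k+L.\qedhere
\]
\end{proof}

\begin{pa}
Propositions~\ref{prop:spor}, \ref{prop:odd}, \ref{prop:small} and~\ref{prop:large} together prove Theorem~\ref{thm:qs}. By Proposition~\ref{prop:red} this completes the proof of Theorem~\ref{thm:main}.
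\end{pa}

\end{document}
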